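# Anabelian reconstruction of $p$-adic varieties of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Résumé.** Le groupe fondamental tempéré géométrique détermine les polycourbes hyperboliques sur $\mathbb C_p$, à conjugaison près des facteurs d'un revêtement fini. Les sous-variétés fermées lisses des produits de courbes hyperboliques se reconstruisent à partir de leurs revêtements étales finis, dès que l'on sait lesquels sont topologiques.

**Abstract.** We prove a Grothendieck conjecture over $\mathbb C_p$, in every dimension and without Galois action. Every hyperbolic polycurve has a finite étale cover which is a product of primitive ones. We show that the tempered fundamental group determines such a product up to conjugating each factor by its own automorphism of $\mathbb C_p$. With the same ambiguity, every smooth closed subvariety of a product of hyperbolic curves is determined by its finite étale covers, once one knows which of them are topological covers of Berkovich spaces.

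**Keywords:** anabelian geometry, Berkovich spaces, tempered fundamental group, hyperbolic polycurves.

## Introduction

Over an algebraically closed field of characteristic zero, the étale fundamental group is constant in smooth proper families, so it cannot detect moduli. A variety over $\mathbb C_p$ also has a Berkovich space, whose topological covers do depend on moduli. André's tempered group $\pi_1^{\rm temp}$ [An] records both kinds of covers. This suggests the following question.

> *Which varieties over $\mathbb C_p$ can be recovered from their covers alone?*

### Results of Mochizuki, Gaulhiac, Lepage and Carlson

The first answers concern curves.

**Theorem** ([M, Corollary 3.11], [G]). *The tempered group of a hyperbolic curve, and more generally of an analytically anabelian curve, determines its skeleton.*

**Theorem** ([L2], [MT]). *The tempered group of a hyperbolic curve defined over $\overline{\mathbb Q}_p$ determines the topological space underlying its analytification.*

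The curve itself was recovered, over $\overline{\mathbb Q}_p$, for punctured Tate curves [L2] and in genus zero [T1].

In higher dimension Grothendieck singled out the *hyperbolic polycurves*. These are the towers $Y=Y_n\to\dots\to Y_0=\mathrm{point}$ whose steps are families of hyperbolic curves. Following work of Mochizuki and Hoshi [H], Carlson recently proved Grothendieck's prediction for them.

**Theorem** ([C]). *A hyperbolic polycurve over a sub-$p$-adic field $K$ is determined by its étale fundamental group together with the projection to $G_K$.*

Over finitely generated fields of characteristic zero, Schmidt and Stix [SS] recover smooth subvarieties of products of hyperbolic curves from their étale homotopy types. Both results depend on the Galois group of the ground field.

### Contents of the article

We prove analogues of these two results over $\mathbb C_p$. Varieties are smooth, connected and quasi-projective. For $\sigma\in G_{\mathbb Q_p}$, viewed as an automorphism of $\mathbb C_p$, let $Y^\sigma$ be the conjugate of $Y$. It has the same fundamental groups as $Y$.

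By the Künneth formula [L1], $B^\sigma\times B'^{\,\tau}$ has the same tempered group as $B\times B'$ for all $\sigma,\tau$. Our first theorem shows that, up to finite covers, this is the only ambiguity.

Call a polycurve *primitive* if it has a tower in which every step but the first is non-isotrivial. Examples are $M_{0,n}$, configuration spaces of hyperbolic curves, and Kodaira fibrations. Every polycurve has a finite étale cover which is a product of primitive ones. If no finite étale cover is a nontrivial product, the polycurve is itself primitive (Proposition 4.2).

**Theorem A.** *Let $Y=Y^{(1)}\times\dots\times Y^{(r)}$ be a product of primitive polycurves over $\mathbb C_p$. Let $X$ be a hyperbolic polycurve, or any projective étale $K(\pi,1)$. For every isomorphism*
$$\varphi:\pi_1^{\rm temp}(X)\xrightarrow{\sim}\pi_1^{\rm temp}(Y)$$
*there are unique $\sigma_1,\dots,\sigma_r\in G_{\mathbb Q_p}$ and a unique $\mathbb C_p$-isomorphism*
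$$X\xrightarrow{\sim}(Y^{(1)})^{\sigma_1}\times\dots\times(Y^{(r)})^{\sigma_r}$$
*inducing the profinite completion of $\varphi$. In particular, if $Y$ is primitive, then $X$ and $Y$ are isomorphic schemes.*

This is a $p$-adic counterpart of the rigidity theorems of Mostow and Siu, with $G_{\mathbb Q_p}$ in place of complex conjugation. By Artin's construction, every variety has a basis of open sets which are polycurves.

The second theorem needs no asphericity. For an open subgroup $H\subset\pi_1(X)$, let $X_H$ be the associated cover. An isomorphism $\alpha:\pi_1(X)\to\pi_1(Y)$ of étale groups *respects topological covers* if, for all open $H'\subset H$, the map $X_{H'}^{\rm an}\to X_H^{\rm an}$ is a topological cover exactly when $Y_{\alpha H'}^{\rm an}\to Y_{\alpha H}^{\rm an}$ is.

**Theorem B.** *Let $X$ and $Y$ be closed subvarieties of products of hyperbolic curves over $\mathbb C_p$. Suppose that $\alpha:\pi_1(X)\xrightarrow{\sim}\pi_1(Y)$ respects topological covers. Then there are a decomposition $X=\prod_a X^{(a)}$, elements $\sigma_a\in G_{\mathbb Q_p}$, and an isomorphism $\prod_a (X^{(a)})^{\sigma_a}\simeq Y$.*

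This applies to all smooth ample hypersurfaces in a product of at least three projective hyperbolic curves. By the Lefschetz theorem they have the same étale group, even with Galois action, and yet their topological covers distinguish them.

Section 1 collects the tools. In §2 we show that a nontrivial pro-$\ell$ element has at most one fixed point on the analytic universal cover of a curve. In §3 we reconstruct curves, over fields possibly larger than $\mathbb C_p$, and deduce that a non-isotrivial family is determined by its profinite monodromy. Theorems A and B are proved in §4.

## 1. Polycurves, pencils and Hodge–Tate forms

Fix a prime $\ell\neq p$ and normalise $|p|=p^{-1}$. The letters $k,k'$ denote complete algebraically closed extensions of $\mathbb C_p$. An isomorphism of schemes is *semilinear* if it lies over an isometric isomorphism of the ground fields. Homomorphisms induced by morphisms are taken up to conjugation. We write $G_K$ for the absolute Galois group of $K$.

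### 1.1. Polycurves

We use the following facts, in characteristic zero.

**(F1)** The geometric group of a hyperbolic curve is torsion-free and centre-free. Its nontrivial topologically finitely generated closed normal subgroups are open. For a polycurve, $\pi_1(Y)\to\pi_1(Y_j)$ is onto, and its kernel is the group of a geometric fibre. Polycurves are étale $K(\pi,1)$'s. Their connected finite étale covers are polycurves, with towers covering the given one. See [H, Propositions 2.3, 2.4] and [C, §2].

**(F2)** A rational map from a variety $X$ to a polycurve is a morphism if the homomorphism it induces factors through $\pi_1(X)$. A dominant morphism to a polycurve is determined by the induced homomorphism. See [H, Lemma 2.10, Proposition 3.2].

**(F3)** A family of hyperbolic curves over a variety is isotrivial if and only if its outer monodromy action is finite. It then becomes constant on a finite étale cover. The Isom scheme of two families is finite and unramified. These statements are classical.

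### 1.2. Pencils

A *pencil* is a surjective morphism onto a hyperbolic curve with geometrically connected generic fibre. For compact Kähler manifolds, the detection of pencils in the profinite group appears in [HLPSV].

**Lemma 1.1.** *Let $Z$ be a variety over a field abstractly isomorphic to $\mathbb C$. Let $\rho$ be a surjection of $\pi_1(Z)$ onto the geometric group $F$ of a hyperbolic curve $B'$.*

1. *There is a unique pencil $Z\to B$ such that $\rho$ factors through $\pi_1(B)$.*
2. *Suppose that $\rho$ factors as $\pi_1(Z)\twoheadrightarrow\Pi\to F$, where the second arrow has topologically finitely generated kernel. Suppose also that $H^1(H,\mathbb F_\ell)=H^1(Z_H,\mathbb F_\ell)$ for all open $H\subset\Pi$. Then $\pi_1(B)\to F$ is an isomorphism.*

*Proof.* (1) Every character $\chi$ of $F$ of finite order satisfies $H^1(F,\overline{\mathbb Q}_\ell(\chi))\ne0$, because the Euler characteristic is negative. Its pullback therefore lies in the locus of rank one local systems on $Z(\mathbb C)$ with nonzero $H^1$. These pullbacks form an infinite divisible group, so their Zariski closure is a nontrivial subtorus of that locus. By Arapura's theorem [Ar], such a subtorus is pulled back from a pencil $Z\to B$.

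The group of a general fibre has normal, topologically finitely generated image in $F$. This image is killed by all characters, so it is trivial by (F1). The quotient of $\pi_1(Z)$ by the fibre group is an orbifold group of $B$. Since $F$ is torsion-free, $\rho$ factors through $\pi_1(B)$.

If $\rho$ factors through a second pencil, a general fibre of that pencil has trivial image in $F$, so it cannot dominate $B$. By symmetry the two pencils coincide.

(2) Let $F'\subset F$ be open with preimage $H\subset \Pi$. With $\mathbb F_\ell$-coefficients,
$$b_1(F')\le b_1(B_{F'})\le b_1(Z_H)=b_1(H)\le b_1(F')+O(1).$$
Letting the index grow shows that $B$ and $B'$ have the same Euler characteristic. The inequality $b_1(B)\ge b_1(B')$ excludes the case where $B$ is affine and $B'$ proper. If $B$ were proper of genus $g$ and $B'$ affine, $H^1(F)$ would be an isotropic subspace of $H^1(B)$ of dimension $2g-1>g$. So the two groups are abstractly isomorphic. Finitely generated profinite groups are Hopfian, which concludes the proof. ∎

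### 1.3. Hodge–Tate forms

Let $V$ be a projective curve over $k$ and $S\subset V(k)$ a finite set. A point $\xi$ of type 2 defines a norm on meromorphic forms. It is normalised by $|dt|_\xi=1$ when $t$ lifts a separating element of the residue field. We have $|d\log f|_\xi\le1$ for all $f$.

**Lemma 1.2.** *Let $c\in H^1(V\setminus S,\mathbb Z_p(1))$, and let $f_n\in k(V)^\times$ represent $c \bmod p^n$. There is a unique $\omega(c)\in H^0(V,\Omega^1(S))$ such that $|\omega(c)-d\log f_n|_\xi\le p^{-n}$ for all $n$ and $\xi$.*

*Proof.* Fix a finite nonempty set $\Xi$ of points of type 2. The residues of $d\log f_n$ outside $S$ are divisible by $p^n$. Take a semistable model which contains $\Xi$ among its components and separates $S$ and the poles in its smooth locus. The residue exact sequence on this model gives a form $\eta_n$, of norm at most $p^{-n}$ on $\Xi$, with $d\log f_n-\eta_n\in H^0(V,\Omega^1(S))$.

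These differences form a Cauchy sequence, since $f_{n+1}/f_n$ is a $p^n$-th power. The limit satisfies the estimate on $\Xi$. The estimate at a single point already characterises the limit, so it does not depend on $\Xi$. ∎

The map $\omega$ is $\mathbb Z_p$-linear and sends the Kummer class of $f$ to $d\log f$. For an open set $U$, put
$$\|c\|_U=\inf\{p^{-n}: c\bmod p^n\text{ is trivial on }U\}.$$

**Lemma 1.3.** *Let $\{|z|\le1\}$ be a disc in $V^{\rm an}\setminus S$. Write $\omega(c)=h\,dz$ and $\lambda=\int_0^zh$, and put $D_r=\{|z|<r\}$. For $r\le p^{-2}$, the restriction of $c$ to $D_r$ is the Kummer class of $\exp\lambda$. As $r\to0$,*
$$|h(0)|\,r\ \le\ \|c\|_{D_r}\ \le\ p^3|h(0)|\,r+o(r).$$

*Proof.* Represent $c\bmod p^n$ on the closed disc by a unit $u$ with $u(0)=1$. Lemma 1.2 gives $|u'/u-h|\le p^{-n}$. Integrating, we get $|\lambda|\le r$ and $|\log u-\lambda|\le p^{-n}r$ on $D_r$. Hence $u/\exp\lambda$ is a $p^n$-th power there.

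If $\exp\lambda=v^{p^n}$ on $D_r$, then $|h(0)|r=p^{-n}|v'(0)|r\le p^{-n}$. Conversely, $\exp(\lambda/p^n)$ converges when $\sup_{D_r}|\lambda|\le p^{-n-2}$. Thus $\|c\|_{D_r}\le p^3\sup_{D_r}|\lambda|$. ∎

For $S=\emptyset$, this local description identifies $\omega$ with the Hodge–Tate map; see [Sc, Lemma 3.24] and [L3, §1]. By the Hodge–Tate exact sequence [Sc, §3], its image spans $H^0(V,\Omega^1)$ over $k$.

## 2. Analytic curves and their universal covers

We call $k$ *minimal* for a curve if the curve descends to no smaller complete algebraically closed field. This is automatic for $k=\mathbb C_p$.

### 2.1. Absorption of ramified covers

Let $V$ be projective of genus at least 2 over $k$. A class in $H^1(V\setminus S,\mu_n)$ is *absorbed* if, for every compact $\Sigma\subset V^{\rm an}\setminus S$, some finite étale cover of $V$ trivialises it over a neighbourhood of $\Sigma$.

A point $P\in V(k)$ is *visible* if, for every closed disc $D\ni P$, the preimage of $V^{\rm an}\setminus D$ in some connected finite étale cover is disconnected. It suffices to check this for small discs. The set $\mathcal Z$ of visible points is closed in $V(k)$. Related covers, with a sheet isomorphic to the exterior of given discs, are constructed over $\overline{\mathbb Q}_p$ in [O]. We do not use that result.

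**Lemma 2.1.** *If $S\subset\mathcal Z$, every class in $H^1(V\setminus S,\mu_n)$ is absorbed.*

*Proof.* It suffices to treat a class $e$ with residues $1,-1$ at two visible points $P_1,P_2$ and no other ramification. Choose disjoint discs $\{|z_i|\le1\}$ centred at $P_i$ and missing $\Sigma$. For small $\varepsilon$, put $D_i=\{|z_i|\le\varepsilon\}$ and $U=V^{\rm an}\setminus(D_1\cup D_2)$. Take a connected Galois étale cover $V'$ in which the preimages of both sets $V^{\rm an}\setminus D_i$ are disconnected.

Form the bipartite graph whose vertices are the components of these two preimages and whose edges are the components over $U$. It is connected, and the Galois group is transitive on each class of vertices. If it had a leaf, one class would consist of leaves and the other would be a single vertex. So it contains a simple cycle. Let $U_0$ be an edge of this cycle.

Choose a point in each edge of the cycle. Join consecutive points by a path inside the intermediate vertex, obtaining a loop $\gamma$ in $V'^{\,\rm an}$. Each path avoids the preimage of one of the $D_i$. A path with no endpoint in $U_0$ leaves $U_0$ as often as it enters. Hence, for one orientation, the algebraic number of exits of $\gamma$ from $U_0$ is $1$ over $D_1$ and $-1$ over $D_2$.

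On a closed oriented annulus a $\mu_n$-torsor is given by a unit, whose degree modulo $n$ is its *residue*. For a class on $V'$, this residue is, up to a fixed sign, the cup product with the topological class counting crossings of the annulus. Evaluation on $\gamma$ extends from topological classes to a linear form on $H^1(V',\mathbb Z/n)$. By Poincaré duality there is $c'\in H^1(V',\mu_n)$ whose residues are the multiplicities of $\gamma$.

Let $c$ be the norm of $c'|_{U_0}$ to $U$. It is trivialised by the Galois closure over $V$ of the cover defined by $c'$. Residues add under norms. So, after a change of sign if necessary, $c-e$ has residue zero on both annuli $\{\varepsilon<|z_i|<1\}$.

On a long closed subannulus, $c-e$ is then given by $1+h$, where $|h|<1$ and $h$ has no constant term. If $\varepsilon$ is small enough in terms of $n$, then $1+h$ has an $n$-th root near the middle circle. Gluing with trivial torsors on the inner discs shows that, near $\Sigma$, the class $c-e$ comes from $V$. Thus $e$ is absorbed. ∎

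The next lemma adapts Lepage's idea that zeros of Hodge–Tate forms create new topology in covers ([L2], [L3, §1]). We need it for every order of vanishing.

**Lemma 2.2.** *Let $S\subset\mathcal Z$ and $c\in H^1(V\setminus S,\mathbb Z_p(1))$ with $\omega(c)\ne0$. Every zero $P$ of $\omega(c)$ is visible.*

*Proof.* Assume $P\notin S$. By Lemma 1.3 there is a coordinate $z$ at $P$ in which $c$ is the Kummer class of $\exp(z^e)$, with $e\ge2$. Take a small disc $D=\{|z|\le\rho\}$ and put $D^\circ=\{|z|<\rho\}$.

Let $W$ be the component through $(0,1)$ of the cover $y^{p^n}=\exp(z^e)$ of $D^\circ$. The function $y$ maps $W$ with degree $e$ onto a disc $\{|y-1|<r_n\}$, where $r_n\to1$. This map is totally ramified over each $p^n$-th root of unity $\zeta$ in that disc.

We claim that $W$ is not a disc for large $n$. Otherwise write $W=\{|t|<1\}$ and $y-1=t^eu(t)$, with $|u|=r_n$ everywhere. The function $v=t^{1-e}dy/dt=eu+tu'$ satisfies $|v|\le r_n$ and $|v(0)|=|e|r_n$. For $\zeta\ne1$ it vanishes at a point $t_\zeta$ with $|t_\zeta|^e=|\zeta-1|/r_n$. For fixed $m$ and large $n$, Jensen's inequality gives
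$$|e|^e\le\prod_{1\neq\zeta\in\mu_{p^m}}\frac{|\zeta-1|}{r_n}=p^{-m}r_n^{1-p^m}.$$
Choose $m$ with $p^{-m}<|e|^e$. The inequality then fails for large $n$, proving the claim.

The curve $W$ is a residue class of a smooth affinoid curve. It is therefore the complement of $b\ge1$ closed discs in a projective curve, of genus $g$ say. For primes $q\neq p$, the claim gives $\dim H^1_c(W,\mathbb F_q)=2g+b-1>0$.

By Lemma 2.1 there are a connected étale cover $V'\to V$ and a component $W'$ over $D^\circ$ which maps onto $W$. Choose $q$ prime to the degree of $W'\to W$, so that $H^1_c(W',\mathbb F_q)\ne0$.

If the preimage of $V^{\rm an}\setminus D$ in $V'$ is disconnected, we are done. Otherwise $V'^{\,\rm an}\setminus W'$ is connected, as one sees by lifting arcs leading out of $D$. Then $H^1_c(W',\mathbb F_q)$ injects into $H^1(V',\mathbb F_q)$. We obtain a connected cyclic cover of $V'$ which is trivial outside $W'$, and it has the required property. ∎

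**Theorem 2.3.** *If $k$ is minimal for $V$, every class in $H^1(V\setminus S,\mu_n)$ is absorbed, for all $S$ and $n$.*

*Proof.* We show that $\mathcal Z=V(k)$. Let $\mathcal M$ be the $\mathbb Q_p$-span of the forms $\omega(c)$ with $c$ ramified only in $\mathcal Z$. By Lemma 2.2, nonzero elements of $\mathcal M$ have all their zeros and poles in $\mathcal Z$. Fix $0\ne\omega_0\in\mathcal M$. Put $\mathcal A=\mathcal M/\omega_0$ and $\mathcal F=\mathbb Q(\mathcal A)\subset k(V)$. By the Hodge–Tate sequence, $\mathcal A$ contains a nonconstant function $f$.

*Step 1: elements of $\mathcal F^\times$ have divisors supported in $\mathcal Z$.* Suppose that $0\neq h\in\mathbb Q[\mathcal A]$ vanishes at $P\notin\mathcal Z$. Take a closed disc $D\ni P$ missing $\mathcal Z$. For $a\in\mathcal A$ and small $s\in\mathbb Q_p$, we have $1-sa\in\mathcal A$. Hence
$$d\log(1-sa)=-\sum_{j\ge1}s^j\,d(a^j)/j$$
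belongs to $\mathcal M$. By induction on $j$, each $d(a^j)$ is a uniform limit on $D$ of elements of $\mathcal M$.

By polarisation the same holds for $d(h^2)$, which is nonzero and vanishes at $P$. A close enough approximation also has a zero in $D$. This is a contradiction.

*Step 2: the constants.* By Step 1, $d\log h\in\mathcal M$ for all $h\in\mathcal F^\times$. So $\mathcal F$ is stable under the derivation $d/\omega_0$. Its field of constants is
$$k_0=\mathcal F\cap k=\{b\in k: f^{-1}(b)\subset\mathcal Z\}.$$
Indeed, if $f^{-1}(b)\subset\mathcal Z$, then $f/(f-b)=d\log(f-b)/d\log f$ lies in $\mathcal F$. The other inclusion is Step 1.

The field $k_0$ is complete because $\mathcal Z$ is closed. It is algebraically closed, by Step 1 applied to $Q(f)$ for $Q\in k_0[T]$.

*Step 3: descent.* Choose $b\in k_0$ whose fibre is reduced and avoids the divisor of $\omega_0$. Since $\mathcal Z$ is infinite, some element of $\mathcal A$ has a pole at exactly one point of this fibre. Together with $f$ it generates $k(V)$, so $k\mathcal F=k(V)$.

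By the Wronskian criterion, $\mathcal F$ and $k$ are linearly disjoint over $k_0$. Hence $V$ descends to $k_0$. Minimality gives $k_0=k$, so $\mathcal Z=V(k)$. ∎

### 2.2. Elliptic elements

Let $L\supset\mathbb C_p$ be complete, with completed algebraic closure $k$. Let $X$ be a hyperbolic curve over $L$ such that $k$ is minimal for $X_k$. Put $\Delta=\pi_1(X_k)$.

From now on $N$ denotes a characteristic open subgroup of $\Delta$. We take it small enough that the compactification $\overline X_N$ has genus at least 2 and is ramified over all cusps. Then $k$ is minimal for $\overline X_N$, since a descent of $\overline X_N$ also descends its automorphisms, their quotient and its branch locus.

The group $\pi_1(X)$ acts on the compact space
$$\mathbb X=\varprojlim_N\overline X_N^{\,\rm an}.$$
An element is *elliptic* if it generates a pro-$\ell$ group and fixes a point of $\mathbb X$.

Let $\Gamma_N$ be the skeleton of $\overline X_N^{\,\rm an}$, subdivided as needed so that no edge is inverted. The space $\mathbb X$ maps to the profinite universal cover of $\Gamma_N$. An element $g$ acting trivially on $\Gamma_N$ acts on this cover by a deck transformation $\theta_N(g)\in\widehat\pi_1(\Gamma_N)$.

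Let $x,x'\in\mathbb X$ retract to vertices $v,v'$. Join their images by a path in the cover with group $H_1(\Gamma_N,\mathbb Z/\ell^m)$, project the path to $\Gamma_N$, and let $m\to\infty$. This defines a chain $[x,x']\in C_1(\Gamma_N,\mathbb Z_\ell)$ with boundary $v'-v$. The construction is additive and equivariant. When $\theta_N(g)$ is defined, its homology class is $[x,gx]$.

**Lemma 2.4.** *For a closed pro-$\ell$ subgroup $E\subset\pi_1(X)$, the following are equivalent.*

1. *$E$ fixes a point of $\mathbb X$.*
2. *All elements of $E$ are elliptic.*
3. *For every $N$, the class of $\theta_N$ in $H_1(\Gamma_N,\mathbb Z_\ell)$ vanishes on an open subgroup of $E$.*

*Proof.* Only (3)⇒(1) needs an argument. The cocycle $g\mapsto[x,gx]$ factors through a finite $\ell$-group. The first cohomology of a finite group in a permutation $\mathbb Z_\ell$-module vanishes, so $[x,gx]=g\beta-\beta$ for some chain $\beta$. Then $v-\partial\beta$ is an invariant $0$-chain of degree one. Hence $E$ fixes a vertex of $\Gamma_N$. We conclude by compactness. ∎

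**Proposition 2.5.** *An elliptic element $g\ne1$ has exactly one fixed point.*

*Proof.* Let $\Phi$ be the fixed set. We first show that it is connected. For $x,x'\in\Phi$ the chain $[x,x']$ is $g$-invariant. At a fixed vertex, the moving edges come in orbits of size divisible by $\ell$. So the part of $[x,x']$ carried by fixed edges has boundary $v'-v$ modulo $\ell$.

The arcs from the images of $x,x'$ to $v,v'$ are also fixed. Thus $\Phi$ maps into a single component of the fixed set in each $\overline X_N^{\,\rm an}$. It is the limit of these components, hence connected.

If $\Phi$ has two points, it therefore has two non-rigid points $x,x'$. Let $\mathcal K$ be the function field of the universal cover of $X$. By Kummer theory there is $w\in\mathcal K^\times$ with $gw=\zeta w$, where $\zeta$ has order $\ell$.

The absolute values $x,x'$ are $g$-invariant, so their restrictions to $\mathcal K^g$ are distinct. They agree on $\mathbb C_p$, so these restrictions are inequivalent. By weak approximation in $\mathcal K^g$ we may assume $|w(x')|<1<|w(x)|$. Choose $\varepsilon\in\mathbb C_p^\times$ with $|\varepsilon w(x)^\ell|<1$, and put
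$$f=\frac{1-w^\ell}{1-\varepsilon w^\ell}.$$

At a zero or pole of $f$, the value of $w$ lies in $\mathbb C_p^\times$, so $g$ does not fix that point. By Theorem 2.3, $f$ has an analytic $\ell$-th root $h$ near the image of $\Phi$ in some $\overline X_N^{\,\rm an}$.

The function $gh/h$ takes values in $\mu_\ell$, so it is constant on $\Phi$. It equals $1$ at $x'$, where $|f-1|<1$. It equals $\zeta$ at $x$, where $|f/w^\ell+1|<1$. This is a contradiction. ∎

Now take $L=k$ and $V=\overline X_N$. For $N'\subset N$, let $R_{N'}\subset V^{\rm an}$ be the image of the fixed points of the elliptic elements of $N\setminus N'$. Write $V_{[2,3]}$ for the set of points of type 2 or 3.

**Lemma 2.6.**

1. *Every finite connected subgraph of $V_{[2,3]}$ lies in some $R_{N'}$.*
2. *The stabiliser in $N$ of a point of $\mathbb X$ is trivial over a point of $X_N(k)$, is $\widehat{\mathbb Z}$ over a cusp, and is a nontrivial pro-$p$ group over a point of type 4.*

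*Proof.* (1) Given a point and a branch at it, choose a rational function $f$ such that $\log|f|$ has slope one along the branch. On a closed initial segment, $f$ is an $\ell$-th power in none of the fields $\mathscr H(\xi)$. It becomes one in some $\overline X_{N'}$ by Theorem 2.3. So the stabilisers in $N/N'$ over this segment have order divisible by $\ell$. Compactness concludes.

(2) Only nontriviality in type 4 is not standard; compare [L3, §4]. Place $\xi$ in a disc on which a rational function $f$ and its derivative are units. Let $\rho>0$ be the radius of $\xi$. If $f$ is a $p^n$-th power in $\mathscr H(\xi)$, it is one on a disc of radius at least $\rho$, so $|f'/f|\rho\le p^{-n}$. This fails for large $n$, and Theorem 2.3 applies. ∎

## 3. Anabelian geometry of curves and of families

An isomorphism $\alpha:\pi_1(X)\to\pi_1(Y)$ between the groups of two varieties is *toric* if, for every open $H$, it matches the topological characters of $H$ and $\alpha H$. Here a character $H\to\mathbb Z_\ell$ is *topological* if it vanishes on the decomposition groups of all points of $X_H^{\rm an}$. For curves, Lemma 2.4 shows that a toric isomorphism matches the elliptic elements.

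**Theorem 3.1.** *Let $X/k$ and $Y/k'$ be hyperbolic curves over minimal fields. Let $\alpha:\pi_1(X)\to\pi_1(Y)$ be an isomorphism matching the elliptic elements. There is a unique $\alpha$-equivariant semilinear isomorphism between the universal covers.*

The proof occupies §§3.1 and 3.2. Put $V=\overline X_N$ and $V'=\overline Y_{\alpha N}$.

### 3.1. Reconstruction of the topological space

The elliptic elements of $N\setminus N'$ form a compact set. The map sending such an element to its fixed point has closed graph, so it is continuous. Hence $R_{N'}$ is a topological quotient of this set.

Two elements $g,g'$ have the same image in $R_{N'}$ exactly when $g'$ and some $N$-conjugate of $g$ generate a pro-$\ell$ group of elliptic elements. This follows from Sylow's theorem, Lemma 2.4 and Proposition 2.5. So $\alpha$ induces compatible homeomorphisms $\phi:R_{N'}\to R_{\alpha N'}$.

By Lemma 2.6(1), $\phi$ embeds each finite connected subgraph of $V_{[2,3]}$ in $V'^{\,\rm an}$. The points of type 2 or 3 are exactly the interior points of arcs. By symmetry, $\phi$ therefore matches $V_{[2,3]}$ with $V'_{[2,3]}$, together with their finite connected subgraphs.

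The space $V^{\rm an}$ is the inverse limit of its large finite subgraphs, along the maps collapsing attached trees [BPR, §5]. So $\phi$ extends to a homeomorphism $V^{\rm an}\to V'^{\,\rm an}$.

These maps are equivariant and compatible as $N$ varies, because this holds on the dense set of points of type 2 or 3. They give an $\alpha$-equivariant homeomorphism $\mathbb X\to\mathbb Y$. By Lemma 2.6(2), it preserves cusps and rigid points.

### 3.2. Reconstruction of the function field

*Step 1: transport of ramified classes.* Identify $\mathbb Z_p(1)$ with $\mathbb Z_p$ on each side. Let $S\subset V(k)$ be finite and contain the cusps. Let $U$ be open and relatively compact in $V^{\rm an}\setminus S$.

A $\mathbb Z/p^n$-torsor on $U$ trivialised by $X_{N'}$ amounts to an $N/N'$-equivariant torsor on the set of components over $U$. Hence $(\alpha,\phi)$ transports such torsors, compatibly with restriction.

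By Theorem 2.3 this applies to the restrictions of any torsor on $V\setminus S$. The transported torsors glue, and the result is algebraic by Berkovich's comparison theorem [B]. We obtain compatible isomorphisms
$$H^1(V\setminus S,\mathbb Z_p)\xrightarrow{\sim}H^1(V'\setminus\phi S,\mathbb Z_p),\qquad c\mapsto c',$$
with $\|c\|_U=\|c'\|_{\phi U}$.

*Step 2: additive maps.* Let $x\in X_N(k)$, and consider only classes unramified at $x$. A small open disc $D_r$ around $x$ is the component of $x$ in the complement of a point on the arc issuing from $x$. So $\phi D_r$ is a small open disc around $\phi x$.

By Lemma 1.3, $\omega(c_0)(x)\ne0$ if and only if $\|c\|_{D_r}=O(\|c_0\|_{D_r})$ for all $c$. This condition is preserved by transport.

Fix $c_0$ with $\omega(c_0)\neq0$, and exclude the finitely many $x$ where $c_0$ ramifies or $\omega(c_0)$ vanishes. Put
$$f_c=\omega(c)/\omega(c_0),\qquad g_c=\omega(c')/\omega(c_0').$$
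Comparing the ratios $\|c\|/\|c_0\|$ on the two sides, Lemma 1.3 gives
$$p^{-6}|f_c(x)|\le|g_c(\phi x)|\le p^6|f_c(x)|.$$
Kummer classes realise every 1-jet of $f_c$ at $x$, and likewise on $V'$. So the rule
$$\sigma_x(f_c(x))=g_c(\phi x)$$
defines a $\mathbb Q_p$-linear bijection $\sigma_x:k\to k'$. It has norm at most $p^6$, and $\sigma_x(1)=1$.

If $x_n\to x$ and $a=f_c(x)$, then
$$\sigma_{x_n}(a)=g_c(\phi x_n)+\sigma_{x_n}(a-f_c(x_n))\longrightarrow\sigma_x(a).$$

*Step 3: multiplicativity.* Let $z$ be a coordinate at $x$. For $a\in k$, choose a class $e_a$ with $f_{e_a}=az+O(z^2)$. For $b\in k^\times$, define $x_n$ by $z(x_n)=p^nb$. Then
$$p^{-n}g_{e_a}(\phi x_n)=\sigma_{x_n}(ab+o(1))\longrightarrow\sigma_x(ab).$$
Thus the rational function $g_{e_a}/g_{e_1}$ takes the value $\sigma_x(ab)/\sigma_x(b)$ at $\phi x$. This function does not depend on $b$. Comparing with $b=1$ gives $\sigma_x(ab)=\sigma_x(a)\sigma_x(b)$.

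So $\sigma_x$ is a field isomorphism. It is isometric, since it and its inverse are bounded.

*Step 4: the function field.* Every nonconstant $f\in k(V)$ can be written
$$f=\frac{d\log(f-1)}{d\log(1-1/f)},$$
so the $f_c$ generate the field $k(V)$. Hence each $f\in k(V)$ determines a unique $Tf\in k'(V')$ with $Tf(\phi x)=\sigma_x(f(x))$ for almost all $x$.

The map $T$ is a field homomorphism, and it is bijective by symmetry. It preserves constants, because $k^\times$ is the group of divisible elements of $k(V)^\times$. Finally, $|Tf(\phi x)|=|f(x)|$ for almost all rigid $x$, hence everywhere by continuity. So $T$ defines a semilinear isomorphism $V\to V'$ inducing $\phi$.

*Step 5: compatibility and uniqueness.* A semilinear automorphism $u$ fixing all rigid points is the identity. Indeed, $uf/f$ is constant for all $f$, and comparing $f$ with $f+1$ shows that $uf=f$ for nonconstant $f$.

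It follows that our isomorphisms are equivariant and compatible as $N$ varies. Any equivariant semilinear isomorphism sends the fixed point of $g$ to that of $\alpha g$. So it induces $\phi$, which gives uniqueness. This proves Theorem 3.1. ∎

### 3.3. Reconstruction of non-isotrivial families

The next result is in the line of those of Hoshi and Mochizuki for the universal curve [HM], and of Tsujimura over Hurwitz stacks [T2]. We borrow Bogomolov's idea of detecting valuations through commuting pairs.

**Theorem 3.2.** *Let $K$ be the function field of a variety $S$ over $\mathbb C_p$. Let $B,B'$ be hyperbolic curves over $K$, with $B'$ non-isotrivial. Every isomorphism $\alpha:\pi_1(B)\to\pi_1(B')$ over $G_K$ is induced by a $K$-isomorphism.*

Since the geometric groups are centre-free, giving $\alpha$ amounts to identifying the two outer actions. In particular $B$ is also non-isotrivial.

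*Proof.* Suppose first that $S$ is a curve. Let $L=\mathscr H(s)$ for a point $s$ of type 3, and let $k$ be its completed algebraic closure. A complete algebraically closed field of definition of $B_k$ contains $\mathbb C_p$ and the coordinates of the moduli point. So it contains the dense subfield $\overline K$. Thus $k$ is minimal for $B_k$, and likewise for $B'_k$.

*Claim: a pro-$\ell$ element $a\neq 1$ of $\pi_1(B_k)$ is elliptic if and only if it lies in a closed subgroup $A\simeq\mathbb Z_\ell^2$ of $\pi_1(B_L)$.*

Suppose that $a\in A$. Abelian pro-$\ell$ subgroups of free profinite groups are procyclic. Hence the kernels of the $\theta_N$ span nonzero subspaces of $A\otimes\mathbb Q$.

These subspaces decrease with $N$, since topological covers pull back to topological covers. Choose $1\neq g\in A$ in their intersection. It is elliptic by Lemma 2.4. Its unique fixed point is fixed by $a$, which commutes with $g$.

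Conversely, suppose that $a$ fixes $x$. Then $x$ lies over a cusp or a point of type 2 or 3. Consider the associated valuation of $L(B)$; for a cusp, compose the order of vanishing with the valuation of $\overline L$. By Abhyankar's theorem its value group is finitely generated over $|\mathbb C_p^\times|$.

Lift $a$ to an $\ell$-Sylow subgroup of the decomposition group in $G_{L(B)}$. The inertia part of this Sylow subgroup is central, since $L$ contains all roots of unity. By finite generation of the value group, it has open image in the pro-$\ell$ tame inertia group $\mathbb Z_\ell$ of $L$. So $a$ commutes with a pro-$\ell$ element whose image in $G_L$ has infinite order. Together they generate $\mathbb Z_\ell^2$. The claim follows.

Theorem 3.1 now gives an isomorphism $\widetilde\phi$ of universal covers, semilinear over an automorphism $\tau$ of $k$. By uniqueness it is equivariant for all of $\pi_1(B_L)$. Hence $\tau$ commutes with $G_L$.

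We show that $\tau=1$. By the Ax–Sen–Tate theorem, $\tau$ preserves each finite extension $L'$ of $L$. Such a field consists of the Laurent series over $\mathbb C_p$ converging on a circle $|t|=r\notin|\mathbb C_p^\times|$.

If $\tau$ acts on $\mu_n$ by the exponent $\chi$, Kummer theory gives $\tau f\equiv f^\chi$ modulo $n$-th powers in $L'$. Taking $f=t$ and absolute values gives $\chi\equiv1$. So $u=\tau f/f$ is a $p^m$-th power for all $m$. Then $|tu'/u|\le p^{-m}$ for all $m$, and $u\in\mathbb C_p$. Comparing $f$ with $f+1$ yields $\tau=1$.

Thus $\widetilde\phi$ is $k$-linear, and it is defined over $\overline K$ by (F3). By uniqueness again it is equivariant for $\pi_1(B)$, so it descends to $K$.

In general, shrink $S$ so that both curves extend to families whose Isom scheme $I\to S$ is finite étale, possibly empty. By the Lefschetz theorem, choose a curve $S'\subset S$ with $\pi_1(S')\to\pi_1(S)$ onto. The restricted families have infinite monodromy. The first case gives a section of $I$ over $S'$ inducing $\alpha$ on geometric groups. By the choice of $S'$, this section extends to $S$. ∎

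## 4. Anabelian geometry in arbitrary dimension

### 4.1. Toric isomorphisms and direct factors

**Lemma 4.1.** *Let $X,Y$ be varieties over $\mathbb C_p$.*

1. *The profinite completion of an isomorphism $\pi_1^{\rm temp}(X)\to\pi_1^{\rm temp}(Y)$ is toric. So is an isomorphism respecting topological covers.*
2. *If a toric isomorphism induces an isomorphism $\pi_1(B)\to\pi_1(B')$ for pencils $X\to B$ and $Y\to B'$, the latter is toric.*

*Proof.* (1) A character $H\to\mathbb Z_\ell$ is topological exactly when it vanishes on all compact subgroups of $\pi_1^{\rm temp}(X_H)$. Indeed, decomposition groups are compact. Conversely, compact subgroups have finite image in the discrete group $\pi_1^{\rm top}(X_H^{\rm an})$, and $\mathbb Z_\ell$ is torsion-free. The second assertion is immediate.

(2) A character on a cover $B_H$ is topological exactly when its pullback to $X_H$ is. For the nontrivial direction, take a curve in $X_H$ dominating $B_H$. It provides, over each non-rigid point, a point with finite residue extension. So the character vanishes on an open subgroup of each decomposition group, hence on all of it. ∎

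**Proposition 4.2.** *A polycurve whose tower has $r$ isotrivial steps, counting the first, has a finite étale cover which is a product of $r$ primitive polycurves.*

*Proof.* We argue by induction on the dimension. Primitivity passes to finite étale covers, by (F1) and the de Franchis theorem. So we may assume that the base of the last step is a product of primitive polycurves. We may also replace its factors by covers.

If the last step is isotrivial, it becomes constant and supplies a new factor. Otherwise write the base as $S\times T$, where $S$ is a primitive factor with infinite monodromy.

The restrictions of the family to the slices $S\times\{t\}$ have the same outer action. They are isomorphic by Theorem 3.2 and (F3). So the family is isotrivial along $T$, and we may assume that $\pi_1(T)$ acts trivially.

The family now has the same outer action as the pullback of a slice. By Theorem 3.2 and (F3) it is that pullback. It therefore extends the tower of $S$ by a non-isotrivial step. ∎

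### 4.2. Reconstruction of polycurves

**Lemma 4.3.** *A bounded constructible complex of $\mathbb F_\ell$-sheaves with no cohomology, on a hyperbolic curve $B$ over an algebraically closed field of characteristic zero, is zero.*

*Proof.* A perverse sheaf $P$ on $B$ has cohomology in degrees $-1,0,1$. So the middle column of the perverse spectral sequence survives. Hence $H^0(B,P)=0$ for each perverse cohomology sheaf $P$ of the complex, and $\chi(B,P)\le0$.

But $\chi(B,P)$ is the sum of $|\chi(B)|\operatorname{rank}P$ and the dimensions of the vanishing cycles. It is positive unless $P=0$. ∎

By Lemma 4.1, Theorem A follows from the next statement.

**Theorem 4.4.** *For $X$ and $Y$ as in Theorem A, the conclusion of Theorem A holds for every toric isomorphism $\alpha:\pi_1(X)\to\pi_1(Y)$.*

*Proof.* Let $B^{(a)}$ be the first curve in the tower of $Y^{(a)}$. Lemma 1.1, with $\Pi=\pi_1(X)$, gives a pencil on $X$ whose group is identified by $\alpha$ with $\pi_1(B^{(a)})$. By Lemma 4.1 and Theorem 3.1, its base is identified with $(B^{(a)})^{\sigma_a}$, for a unique $\sigma_a$.

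Replace each $Y^{(a)}$ by its conjugate under $\sigma_a$. The toric hypothesis will not be used again. Give $Y$ a tower $(Y_j)_{j\le n}$ with $Y_r=\prod_aB^{(a)}$ and with all later steps non-isotrivial. Let $\Pi_j$ be the kernel of $\pi_1(X)\to\pi_1(Y_j)$. We prove two assertions by induction.

- $(a_j)$ There is a morphism $f_j:X\to Y_j$, lifting $f_{j-1}$, which induces the given homomorphism.
- $(b_j)$ If $Z_j$ is its geometric generic fibre, then $H^*(\Pi_j,M)\to H^*(Z_j,M)$ is bijective for every finite $\mathbb F_\ell[\pi_1(X)]$-module $M$.

We already have $(a_j)$ for $j\le r$. Assertion $(b_0)$ holds because $X$ is a $K(\pi,1)$.

*$(b_j)$ and $(a_{j+1})$ imply $(b_{j+1})$.* Let $\overline B'$ be the geometric generic fibre of $Y_{j+1}\to Y_j$, and let $f:Z_j\to\overline B'$ be the induced map. The complex $R\Gamma(\Pi_{j+1},M)$ has finite total cohomology by (F1). It carries an action of $\Pi_j/\Pi_{j+1}=\pi_1(\overline B')$.

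So it defines a constructible complex $\mathcal L$ on $\overline B'$, with a base change map $\mathcal L\to Rf_*M$. Since $\overline B'$ is a $K(\pi,1)$, the induced map on cohomology is the one in $(b_j)$. The cone is therefore zero by Lemma 4.3. Taking the geometric generic stalk gives $(b_{j+1})$.

*For $j\ge r$, $(a_j)$ and $(b_j)$ imply $(a_{j+1})$.* Applied to permutation modules in degree zero, $(b_j)$ shows that $Z_j$ is connected and that $\pi_1(Z_j)\to\Pi_j$ is onto.

Every open $H\subset\Pi_j$ is the intersection of $\Pi_j$ with an open subgroup $\widetilde H$ of $\pi_1(X)$. Then $\mathbb F_\ell[\Pi_j/H]$ is a direct summand of $\mathbb F_\ell[\pi_1(X)/\widetilde H]$. So $(b_j)$ also gives the cohomological hypothesis of Lemma 1.1(2).

We obtain a pencil on $Z_j$ with group $\Pi_j/\Pi_{j+1}$. Since $\Pi_{j+1}$ is normal in $\pi_1(X)$, uniqueness shows that this pencil descends to $K=\mathbb C_p(Y_j)$. Call its base $B$, and let $B'$ be the generic fibre of $Y_{j+1}\to Y_j$.

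The group of the generic fibre of $f_j$ surjects onto $\pi_1(B)$ and onto
$$\pi_1(B')=\pi_1(Y_{j+1})\times_{\pi_1(Y_j)}G_K,$$
with the same kernel. By Theorem 3.2, the resulting isomorphism comes from a $K$-isomorphism $B\simeq B'$. We get a rational map $X\dashrightarrow Y_{j+1}$ inducing the given homomorphism. It is a morphism by (F2).

*Conclusion.* We have a morphism $f_n:X\to Y$ which induces $\alpha$ and has connected geometric generic fibre. It contracts no curve:

- If $X$ is a polycurve, every curve in $X$ dominates a fibre of some step, so it has infinite image in $\pi_1(X)$.
- If $X$ is projective, $f_n$ is bijective on $\ell$-adic cohomology, so an ample class is a pullback.

Hence $f_n$ is quasi-finite and birational. In the first case its inverse is a morphism by (F2). In the second case $f_n$ is finite, hence an isomorphism.

The $\sigma_a$ are unique by Lemma 1.1 and Theorem 3.1. The isomorphism is then unique by (F2). ∎

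### 4.3. Reconstruction of subvarieties

*Proof of Theorem B.* We may assume that $X$ and $Y$ have positive dimension.

*Step 1: matching the pencils.* Let $Y\to B'$ be a pencil. Applying Lemma 1.1(1) twice gives pencils $X\to B$ and $Y\to B''$, with surjections
$$\pi_1(B'')\to\pi_1(B)\to\pi_1(B').$$
By uniqueness $B''=B'$ and the composite is the identity. So $\alpha$ matches the pencils of $X$ and $Y$ and identifies their groups. By Lemma 4.1 and Theorem 3.1, these identifications come from semilinear isomorphisms.

Every nonconstant map to a hyperbolic curve factors through a pencil. We can therefore choose finitely many matching pencils giving closed immersions
$$(f_i):X\hookrightarrow\prod_iB_i,\qquad Y\hookrightarrow\prod_iB'_i.$$
Let $\phi_i:B_i\to B_i'$ be the semilinear isomorphisms, and let $\phi=\prod_i\phi_i$ act on $\mathbb C_p$-points.

*Step 2: $\phi(X(\mathbb C_p))=Y(\mathbb C_p)$.* Let $\overline Y$ be the closure of $Y$ in the product of the compactified curves $\overline{B'_i}$. Let $\Sigma$ be the image of $\overline Y^{\rm an}$ in the topological product of their analytifications. It is compact.

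Given $x\in X(\mathbb C_p)$, choose an irreducible curve through $x$ on which no $f_i$ is constant. Let $\xi$ be a point of type 3 on it. Let $g\in\pi_1(X)$ be the image of a generator of an $\ell$-Sylow subgroup of $G_{\mathscr H(\xi)}$.

The $\ell$-Sylow subgroup $\mathbb Z_\ell$ at $f_i\xi$ injects into $\pi_1(B_i)$, by Lemma 2.6(1) and torsion-freeness. So $f_{i*}g$ is a nontrivial elliptic element. Its fixed point lies over $f_i\xi$.

Let $H$ be an open normal subgroup not containing $g$. The cover associated with $\langle g^\ell\rangle H\subset\langle g\rangle H$ is not topological. By hypothesis the same holds on $Y$. Hence some stabiliser in the cyclic $\ell$-group $\alpha(\langle g\rangle H)/\alpha H$ is the whole group. In other words, $\alpha g$ has a fixed point on $Y_{\alpha H}^{\rm an}$.

Project these points to the covers of the $B_i'$, and let $H$ shrink. By compactness, $\alpha g$ fixes a point of $\prod_i\mathbb B_i'$ lying over $\Sigma$, where $\mathbb B'_i$ is the space of §2.2. By Proposition 2.5, this point lies over $(\phi_if_i\xi)_i$.

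Letting $\xi\to x$ gives $\phi(x)\in\Sigma$. A point whose coordinates are all rigid is rigid. Since $Y$ is closed in $\prod_i B_i'$, we get $\phi(x)\in Y(\mathbb C_p)$. The other inclusion follows by symmetry.

*Step 3: the decomposition.* Group the indices according to the automorphism of $\mathbb C_p$ underlying $\phi_i$. Let $\sigma_1,\dots,\sigma_r$ be the distinct automorphisms that occur. Let $X^{(a)}$ be the closure of the projection of $X$ to the $a$-th group of factors.

The points $(\sigma_1x,\dots,\sigma_rx)$ are Zariski dense in $\prod_aX^{\sigma_a}$. For affine space this is Artin's theorem that distinct automorphisms of a field of characteristic zero are algebraically independent. The general case follows by a dimension count, using a generically finite dominant rational map to affine space.

By Step 2, $Y$ therefore contains $\prod_a(X^{(a)})^{\sigma_a}$. Since $X\subset\prod_aX^{(a)}$ and $\phi(X(\mathbb C_p))=Y(\mathbb C_p)$, both inclusions are equalities. ∎

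**Remark 4.5.** The isomorphism just constructed agrees with $\alpha$ on the groups of the $B_i'$. So it induces $\alpha$ whenever $\pi_1(Y)$ injects into their product.

**Remark 4.6.** Let $X$ be a smooth ample hypersurface in a product $P$ of at least three projective hyperbolic curves. Since the dimensions differ, the isomorphism $\pi_1(X)\to\pi_1(P)$ cannot respect topological covers. So $\pi_1^{\rm top}(X_H^{\rm an})\to\pi_1^{\rm top}(P_H^{\rm an})$ is not an isomorphism for some $H$. Thus the Lefschetz theorem fails for topological fundamental groups of Berkovich spaces, in arbitrarily large dimension.

We leave three questions open.

- Does the tempered group of a polycurve always inject into its profinite completion? Theorem A only identifies the completion of $\varphi$.
- Is $\alpha$ itself always geometric in Theorem B?
- Does Theorem B hold for subvarieties of $M_{g,n}$?
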